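\documentclass{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\rM}{\mathrm M}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\OS}{OS}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\eu}{eu}

\title[Canonical forms and triangulations]{Canonical forms and the topology of oriented matroid triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Eur and Lam showed that the canonical form of an oriented matroid is a sum over the bases of any triangulation. We lift their formula from the Orlik--Solomon algebra to an identity between functions on covectors, and we show that the lifted identity characterizes triangulations. It follows from a stronger fact: every open half-space of a triangulation is contractible. Using this, we prove that every triangulation of an oriented matroid is a PL ball or a PL sphere. This was previously known for Euclidean oriented matroids, by work of Anderson.
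\end{abstract}

\maketitle

\section{Introduction}

The canonical form of a polytope, in the sense of positive geometry \cite{ABL}, can be computed from any triangulation of the polar polytope. The reason is an identity of indicator functions. Because polarity is a valuation \cite{Law}, such a triangulation expresses the cone over the polytope as a signed sum of simpler cones. The identity applies to every valuation, and the canonical form sees only its leading terms. Filliman duality \cite{Fil,Kup} is another of its consequences.

\smallskip
Eur and Lam \cite[Theorem 2.5]{EL} extended the formula for the canonical form to all oriented matroids. For a triangulation $\Delta$ of an oriented matroid $\cM$ with chirotope $\chi$, they proved that the element $\sum_{B\in\Delta}\chi(B)e_B$ of the Orlik--Solomon algebra solves a residue recursion, and hence is independent of $\Delta$. These elements are used in \cite{Lam,CP}.

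\smallskip
The full identity concerns the topology of $\Delta$, which is much less accessible when $\cM$ is not realizable. Triangulations of oriented matroids go back to Billera and Munson \cite{BM}, and they are the local models of MacPherson's combinatorial differential manifolds \cite{Mac}. Anderson \cite{And} proved that they are PL balls or spheres when $\cM$ is Euclidean. The general case is discussed as an open problem by Santos \cite{San} and Rambau \cite{Ram}, and we know of no later solution, even up to homology. Here we prove the full identity and solve this problem.

\smallskip
In Section~\ref{sec:main}, we state our main result, Theorem~\ref{thm:main}. It gives the identity for every triangulation of every oriented matroid, shows that no other set of bases satisfies it, and determines the PL type of a triangulation. Corollary~\ref{cor:quotient} deduces that one triangulation of $\cM$ computes the canonical forms of all quotients of $\cM$. The theorem of Eur and Lam is the case where the quotient is $\cM$ itself. Corollary~\ref{cor:Fil} is an exact Filliman duality for oriented matroids.

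\smallskip
In Section~\ref{sec:half}, we show that the open half-spaces of $\Delta$ are the homotopy fibers of a map from $\Delta$ to a space of covectors. A dimension count forces these fibers to be contractible, and the identity follows.

\smallskip
In Section~\ref{sec:PL}, we pass from homotopy type to PL type. The PL Poincar\'e theorem does this in all dimensions but four, and there we use an open book decomposition. We also show that a triangulation never contains both halves of a circuit. Section~\ref{sec:ex} works out two examples.

\section{Canonical forms and Heaviside functions}\label{sec:main}

Our reference for oriented matroids is \cite{BLVSWZ}. Let $\cM$ be an oriented matroid of rank $r\geq 1$ on a finite set $E$, with underlying matroid $\rM$. Loops are allowed unless we say otherwise. A sign vector $X$ has positive and negative parts $X^+,X^-\subseteq E$, and is \emph{nonnegative} if $X^-=\emptyset$. We write $X\leq Y$ if $X^+\subseteq Y^+$ and $X^-\subseteq Y^-$. Let $\cL=\cL(\cM)$ be the poset of covectors. An oriented matroid is \emph{totally cyclic} if $0$ is its only nonnegative covector; this includes the case of rank zero. For a single-element extension $\cM\cup p$ and $S\subseteq E$, we write $p\in\conv(S)$ if some signed circuit $C$ has $C^-=\{p\}$ and $C^+\subseteq S$.

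We identify a poset with its order complex, and a simplicial complex with its geometric realization. Simplicial complexes contain the empty face, and connected spaces are nonempty. We write $\Delta[S]$ for the subcomplex of $\Delta$ induced on $S$, and $\eu$ for the Euler characteristic.

The following standard facts come from the topological representation theorem and the Farkas lemma.

\begin{prop}\label{prop:OM} \cite[Sections 3.4, 4.3, 5.1, 5.2]{BLVSWZ}
\begin{enumerate}
\item The poset $\cL\setminus 0$ is an $(r-1)$-sphere.
\item Let $V$ be a nonzero sign vector. The intersection of open hemispheres $\{X\in\cL: X\geq V\}$ is empty if $C\leq V$ for some signed circuit $C$, and is contractible otherwise.
\item We have $p\in\conv(S)$ if and only if no covector of $\cM\cup p$ is nonnegative on $S$ and negative at $p$.
\end{enumerate}
\end{prop}

Let $\Delta$ be the simplicial complex generated by a nonempty set of bases of $\cM$. The letter $B$ always denotes a basis. Consider three conditions.
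\begin{itemize}
\item[(I)] For every extension $\cM\cup p$ and all $B,B'\in\Delta$, if $p\in\conv(B)$ and $p\in\conv(B')$, then $p\in\conv(B\cap B')$.
\item[(P)] Every face of $\Delta$ with $r-1$ elements lies in the zero set of a nonnegative cocircuit, or lies in at least two bases of $\Delta$.
\item[(C)] For every extension $\cM\cup p$ with $p\in\conv(E)$, some $B\in\Delta$ has $p\in\conv(B)$.
\end{itemize}
The complex $\Delta$ is a \emph{triangulation} of $\cM$ if it satisfies (I) and (P).

\begin{prop}\label{prop:San} \cite[Theorem 2.4]{San}
\begin{enumerate}
\item The complex $\Delta$ is a triangulation if and only if it satisfies (I) and (C).
\item In rank one, a triangulation consists of two antiparallel elements if $\cM$ is totally cyclic, and of a single element otherwise.
\item If $\tau$ is a face of a triangulation and $|\tau|<r$, then the link $\lk\tau$ is a triangulation of $\cM/\tau$.
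\end{enumerate}
\end{prop}

For $i\in E$, the \emph{Heaviside function} $h_i\colon\cL\to\ZZ$ takes the value $0$ at $X$ if $X(i)=-$, and the value $1$ otherwise. Put $h_S=\prod_{i\in S}h_i$. Thus $h_E$ is the indicator function of the nonnegative covectors, which form the closed positive tope when $\cM$ is acyclic. Other topes are covered by reorienting. Finally, set
\[
\Delta^\circ:=\{\sigma\in\Delta : \cM/\sigma \text{ is totally cyclic}\}.
\]
This set contains every basis in $\Delta$.

\begin{thm}\label{thm:main}
Let $\Delta$ be the simplicial complex generated by a nonempty set of bases of $\cM$. The following are equivalent.
\begin{enumerate}
\item The complex $\Delta$ is a triangulation of $\cM$.
\item For every covector $X$ with $X^+\neq\emptyset$, the complex $\Delta[X^+]$ is contractible.
\item As functions on $\cL$,
\begin{equation}\label{eq:all}
h_E=\sum_{\sigma\in\Delta}\ \prod_{i\in\sigma}(h_i-1).
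\end{equation}
\end{enumerate}
When these conditions hold, we also have
\begin{equation}\label{eq:int}
h_E=\sum_{\sigma\in\Delta^\circ}(-1)^{r-|\sigma|}\,h_\sigma .
\end{equation}
Moreover, $\Delta$ is then a PL $(r-1)$-sphere if $\cM$ is totally cyclic, and a PL $(r-1)$-ball with boundary $\Delta\setminus\Delta^\circ$ otherwise.
\end{thm}

The proof occupies Sections~\ref{sec:half} and~\ref{sec:PL}. We first explain how the theorem contains that of Eur and Lam.

Suppose that $\cM$ is loopless, with chirotope $\chi$, and let $\OS^\bullet(\rM)$ be its integral Orlik--Solomon algebra. For an atom $a$, the residue $\Res_a\colon\OS^r(\rM)\to\OS^{r-1}(\rM/a)$ sends $e_I\wedge e_i$ to $e_I$ when $i\in a$ and $I\cap a=\emptyset$, and kills the monomials that avoid $a$. An element of $\OS^r(\rM)$ is determined by its residues. This is clear for $r=1$, and follows from \cite[Proposition 2.1 and Lemma 2.4]{EL} for $r\geq 2$. For $i\in a$, let $\chi/i$ be the chirotope $I\mapsto\chi(I,i)$ of $\cM/a$.

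The \emph{canonical form} $\Omega(\cM,\chi)\in\OS^r(\rM)$ is specified by $\Omega(\cM,\chi)=\chi(\emptyset)$ in rank zero and
\begin{equation}\label{eq:rec}
\Res_a\Omega(\cM,\chi)=
\begin{cases}
\Omega(\cM/a,\chi/i) & \text{if $\cM|_a$ is acyclic, where $i\in a$,}\\
0&\text{otherwise.}
\end{cases}
\end{equation}
Eur and Lam \cite[Theorems 2.5 and 2.11]{EL} show that $\sum_{B\in\Delta}\chi(B)e_B$ solves this recursion for every triangulation $\Delta$. We use the non-reduced version of their theorem. The reduced version is its image under the isomorphism $\partial\colon\OS^r(\rM)\to\overline{\OS}{}^{\,r-1}(\rM)$, up to the sign convention for $\partial$.

The next proposition extracts the leading term of a function on topes. It is not new in substance. The realizable case is due to Varchenko and Gelfand \cite{VG}, and related constructions appear in \cite{GR,BD,KKT}. We include a proof that does not use triangulations. Let $i$ lie in the atom $a$. Each tope $Q$ of $\cM/a$ extends to exactly two topes $Q_+$ and $Q_-$ of $\cM$, labeled by their signs at $i$. For a function $f$ on topes, put $(\delta_if)(Q)=f(Q_+)-f(Q_-)$.

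\begin{prop}\label{prop:symbol}
There is a unique additive map $\Omega_\chi$ from integer-valued functions on the topes of $\cM$ to $\OS^r(\rM)$ such that, for independent $I$,
\[
\Omega_\chi(h_I)=\epsilon_\chi(I):=
\begin{cases}\chi(I)e_I&\text{if $I$ is a basis,}\\ 0&\text{otherwise.}\end{cases}
\]
It satisfies $\Res_a\Omega_\chi(f)=\Omega_{\chi/i}(\delta_if)$. In particular, $\Omega_\chi(h_E)$ solves \eqref{eq:rec}.
\end{prop}

\begin{proof}
The functions $h_S$ span all functions on topes. For a signed circuit $C$, the product $\prod_{i\in C^+}h_i\prod_{i\in C^-}(1-h_i)$ vanishes on topes. Hence, on topes, each $h_S$ is an integer combination of the $h_I$ with $I\subseteq S$ independent. This gives uniqueness.

For existence we induct on the rank, starting from the trivial case of rank zero. Let $I$ be independent. If $I\cap a=\emptyset$, then $\delta_ih_I=0$ and $\Res_a\epsilon_\chi(I)=0$. If $I\cap a=\{j\}$, then
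\[
\delta_ih_I=\pm h_{I\setminus j}\qquad\text{and}\qquad \Res_a\epsilon_\chi(I)=\pm\epsilon_{\chi/i}(I\setminus j),
\]
where both signs are $+$ if $j$ is parallel to $i$, and both are $-$ if it is antiparallel. So whenever $f=\sum c_Ih_I$, the residues of $\sum c_I\epsilon_\chi(I)$ are the elements $\Omega_{\chi/i}(\delta_if)$. They depend only on $f$, and therefore so does $\sum c_I\epsilon_\chi(I)$. Finally, $\delta_ih_E$ equals $h_{E\setminus a}$ if $\cM|_a$ is acyclic, and is zero otherwise.
\end{proof}

A \emph{quotient} of $\cM$ is an oriented matroid $\cN$ on $E$ with $\cL(\cN)\subseteq\cL(\cM)$. Examples are the general truncations, which are used in \cite[Section 4]{EL} to define canonical forms of lower degree.

\begin{cor}\label{cor:quotient}
Let $\Delta$ be a triangulation of $\cM$, and let $\cN$ be a loopless quotient of $\cM$ with chirotope $\psi$. In the Orlik--Solomon algebra of $\cN$,
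\[
\Omega(\cN,\psi)=\sum_{\substack{\sigma\in\Delta^\circ\\ \sigma\text{ spans }\cN}}(-1)^{r-|\sigma|}\,\Omega(\cN|_\sigma,\psi|_\sigma).
\]
For $\cN=\cM$, this is the formula $\Omega(\cM,\chi)=\sum_{B\in\Delta}\chi(B)e_B$ of Eur and Lam.
\end{cor}

\begin{proof}
Restrict \eqref{eq:int} to the topes of $\cN$ and apply $\Omega_\psi$. On the topes of $\cN|_\sigma$, write $h_\sigma=\sum c_Ih_I$ with each $I\subseteq\sigma$ independent in $\cN$. The same expansion holds on the topes of $\cN$. Thus $\Omega_\psi(h_\sigma)$ is the image of $\Omega(\cN|_\sigma,\psi|_\sigma)$ if $\sigma$ spans $\cN$, and is zero otherwise.
\end{proof}

There is also a version of \eqref{eq:all} with one term for each basis. Let $\cM\cup q$ be a general extension, so that $B\cup q$ is a circuit for every basis $B$ of $\cM$. Sign this circuit so that $q$ is negative, and let $B^-$ be the set of its negative elements in $B$.

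\begin{cor}\label{cor:Fil}
Let $\Delta$ be a triangulation of $\cM$, and suppose that $q\in\conv(E)$. As functions on $\cL$,
\[
h_E=\sum_{B\in\Delta}(-1)^{|B^-|}\,\one_{\{X\,:\,X^-\cap B=B^-\}}.
\]
\end{cor}

\begin{proof}
We claim that each $\sigma\in\Delta$ satisfies $B^-\subseteq\sigma\subseteq B$ for exactly one $B\in\Delta$. This is clear if $\sigma$ is a basis. Otherwise, $(\cM\cup q)/\sigma$ is a general extension of $\cM/\sigma$ with $q\in\conv(E\setminus\sigma)$. For $B\supseteq\sigma$, it has $q\in\conv(B\setminus\sigma)$ exactly when $B^-\subseteq\sigma$. Conditions (C) and (I) for $\lk\sigma$ now give the claim. The terms of \eqref{eq:all} with $B^-\subseteq\sigma\subseteq B$ add up to $h_{B\setminus B^-}\prod_{i\in B^-}(h_i-1)$, which is the term displayed above.
\end{proof}

\begin{rem}
On topes, Corollary~\ref{cor:Fil}, and with it \eqref{eq:all}, can also be extracted from \cite{EL} by combining Theorems 2.5 and 4.2 with Proposition 4.4 there. That route computes Euler characteristics only. It does not give contractibility, the PL type, or the implication (3)$\Rightarrow$(1).
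\end{rem}

\section{Half-spaces of a triangulation}\label{sec:half}

We use Quillen's Theorems A and B \cite{Qui} for a map of posets $\pi\colon P\to Q$. Theorem A says that $\pi$ is a homotopy equivalence if all the fibers $\pi^{-1}(Q_{\leq x})$, or all the fibers $\pi^{-1}(Q_{\geq x})$, are contractible. Theorem B says that if $\pi^{-1}(Q_{\leq x})\hookrightarrow\pi^{-1}(Q_{\leq y})$ is a homotopy equivalence for all $x\leq y$, then $\pi^{-1}(Q_{\leq x})$ is homotopy equivalent to the homotopy fiber of $\pi$ over $x$. Anderson and Davis \cite{AD} applied these tools to covector posets in their study of matroid bundles.

Let $\cL^+:=\{X\in\cL: X^+\neq\emptyset\}$.

\begin{lem}\label{lem:base}
The poset $\cL^+$ is an $(r-1)$-sphere if $\cM$ is totally cyclic, and is contractible otherwise.
\end{lem}

\begin{proof}
In the first case, $\cL^+=\cL\setminus 0$. In the second, take a nonnegative covector $V$ and an element $j\in V^+$. Cover $\cL^+$ by the order filters $\{X: X(i)=+\}$. By Proposition~\ref{prop:OM}(2) and the nerve theorem, $\cL^+$ is homotopy equivalent to the complex of sets $S$ with $S\subseteq X^+$ for some covector $X$. If $S\subseteq X^+$, then $S\cup j\subseteq(V\circ X)^+$. So this complex is a cone with apex $j$.
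\end{proof}

\begin{lem}\label{lem:fib}
Let $\Gamma$ be a simplicial complex whose faces are independent in $\cM$. Suppose that $\Gamma[X^+]\hookrightarrow\Gamma[Y^+]$ is a homotopy equivalence for all $X\leq Y$ in $\cL^+$.
\begin{enumerate}
\item There is a map $\Gamma\to\cL^+$ whose homotopy fiber over each $X$ is homotopy equivalent to $\Gamma[X^+]$.
\item If the complexes $\Gamma[X^+]$ for $X\in\cL^+$ are all connected, then they are all contractible.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), consider the poset
\begin{equation}\label{eq:Pi}
\Pi=\{(\sigma,X)\in\Gamma\times\cL^+ : \emptyset\neq\sigma\subseteq X^+\},
\end{equation}
ordered componentwise. For a nonempty face $\sigma$, the subposet $\{(\sigma',X)\in\Pi:\sigma'\supseteq\sigma\}$ deformation retracts onto a copy of $\{X:\sigma\subseteq X^+\}$ by $(\sigma',X)\mapsto(\sigma,X)$. Since $\sigma$ is independent, this is contractible by Proposition~\ref{prop:OM}(2). Theorem A gives $\Pi\simeq\Gamma$.

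For $X\in\cL^+$, the first projection maps $\{(\sigma,Y)\in\Pi: Y\leq X\}$ to $\Gamma[X^+]$. This map has homotopy inverse $\sigma\mapsto(\sigma,X)$, and it commutes with the inclusions for varying $X$. So Theorem B applies to $\Pi\to\cL^+$ and proves (1).

For (2), we induct on $r$. If $r=1$, the complexes are connected and zero-dimensional. Let $r\geq 2$. Then $\cL^+$ is connected, so all the complexes $\Gamma[X^+]$ are homotopy equivalent to any one of them, say $F$.

Suppose that $\cM$ is not totally cyclic. Let $V$ be a nonnegative cocircuit, with zero set $H$. Any covector of $\cM|_H$, extended by $-$ outside $H$, is a covector of $\cM$: it equals $(-V)\circ X$ for any lift $X$. This operation preserves the order and the positive part. Hence the pair $(\cM|_H,\Gamma[H])$, of rank $r-1\geq 1$, satisfies the hypotheses, and $F$ is contractible by induction.

Suppose now that $\cM$ is totally cyclic, and put $d=r-1$. By (1), we have a homotopy fiber sequence
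\[
F\longrightarrow\Gamma\longrightarrow S^d
\]
in which $F$ and $\Gamma$ are finite connected complexes and $\dim\Gamma\leq d$.

If $d=1$, then $F$ is homotopy equivalent to an infinite cyclic cover of the graph $\Gamma$. A cycle in this cover would have infinitely many disjoint translates, whereas $H_1(F)$ is finitely generated. So the cover is a tree.

Let $d\geq 2$. Put $G=\pi_1(\Gamma)$, let $\widetilde\Gamma$ be the universal cover, and let $\widetilde F\to F$ be its pullback to $F$. Then $\widetilde F$ is a finite-dimensional complex, and it is the homotopy fiber of $\widetilde\Gamma\to S^d$. It is connected because $S^d$ is simply connected. The Wang sequence contains the exact segments
\[
H_{k+d}(\widetilde\Gamma)\longrightarrow H_k(\widetilde F)\longrightarrow H_{k+d-1}(\widetilde F).
\]
For $k\geq 1$, the left term vanishes because $\dim\widetilde\Gamma\leq d$. Thus $H_k(\widetilde F)$ injects into $H_{k+m(d-1)}(\widetilde F)$ for every $m\geq 1$, and so it is zero. It follows that $\widetilde\Gamma\to S^d$ is a homology isomorphism of simply connected complexes. It is therefore a homotopy equivalence, and $\widetilde F$ is contractible.

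It remains to see that $G$ is trivial. The group of simplicial $d$-cycles of $\widetilde\Gamma$ is $H_d(\widetilde\Gamma)\cong\ZZ$. The vertices in the support of a generator form a finite nonempty set on which $G$ acts freely, so $G$ is finite. Then $1=\eu(\widetilde F)=|G|\eu(F)$ forces $|G|=1$.
\end{proof}

\begin{prop}\label{prop:half}
Let $\Delta$ be a triangulation of $\cM$. If $X\in\cL^+$ and $X^+\subseteq S\subseteq E\setminus X^-$, then $\Delta[S]$ is contractible. Moreover, $\Delta\simeq\cL^+$.
\end{prop}

\begin{proof}
We induct on $r$, and first show that $\Delta[X^+]\hookrightarrow\Delta[S]$ is a homotopy equivalence. List the nonempty faces $\tau$ of $\Delta[S\setminus X^+]$ in order of increasing size, and put $L_\tau=(\lk\tau)[X^+]$. We obtain $\Delta[S]$ from $\Delta[X^+]$ by attaching, in this order, the joins $\tau*L_\tau$ along $\partial\tau*L_\tau$. Since $X$ vanishes on $\tau$, it gives a covector of $\cM/\tau$ with positive part $X^+$. In particular, the rank of $\cM/\tau$ lies between $1$ and $r-1$. By Proposition~\ref{prop:San}(3) and induction, $L_\tau$ is contractible. So both joins are contractible, and each attachment is a homotopy equivalence.

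Taking $S=Y^+$ for $Y\geq X$, we see that Lemma~\ref{lem:fib} applies to $\Delta$. Both assertions will follow from that lemma once we know that every $\Delta[X^+]$ is connected.

For $r=1$, this is Proposition~\ref{prop:San}(2). For $r=2$, realize $\cM$ by vectors in $\RR^2$. Every further vector defines an extension. So (I) and (C) show that radial projection identifies $\Delta$ with the set of unit vectors in the convex cone spanned by $E$. A linear form with sign vector $X$ is positive on a nonempty arc of this set, and this arc deformation retracts onto $\Delta[X^+]$.

For $r\geq 3$, the space $\cL^+$ is simply connected. By Lemma~\ref{lem:fib}(1), it suffices to show that $\Delta$ is connected. A connected component $\Delta'$ inherits (I) and (P), so it satisfies (C). Given $B\in\Delta$, let $p$ be a parallel copy of an element of $B$. Then $p\in\conv(B')$ for some $B'\in\Delta'$, and so $p\in\conv(B\cap B')$. As $p$ is not a loop, $B$ meets $B'$. Hence $\Delta'=\Delta$.
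\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, except for the PL type]
Proposition~\ref{prop:half} gives (1)$\Rightarrow$(2).

Assume (2). The value of the right side of \eqref{eq:all} at $X$ is
\[
\sum_{\sigma\in\Delta[X^-]}(-1)^{|\sigma|}=1-\eu(\Delta[X^-]).
\]
This is $1$ if $X^-=\emptyset$. Otherwise it is $0$, by (2) applied to $-X$. So (3) holds.

Assume (3), and fix an extension $\cM\cup p$. Pull \eqref{eq:all} back to the covectors of $\cM\cup p$, and apply the functional of Lemma~\ref{lem:nu} below. Writing $[\,\cdot\,]$ for the truth value, we obtain
\[
[p\in\conv(E)]=\sum_{\sigma\in\Delta}\ \sum_{\tau\subseteq\sigma}(-1)^{|\sigma\setminus\tau|}\,[p\in\conv(\tau)].
\]
Since $\sigma$ is independent, $\sigma\cup p$ contains at most one circuit. Thus the inner sum is $1$ if there is a signed circuit with positive part $\sigma$ and negative part $\{p\}$, and is $0$ otherwise. When $p\in\conv(E)$, there is therefore exactly one such face $\sigma$. A basis $B\in\Delta$ has $p\in\conv(B)$ if and only if it contains this face. This proves (C) and (I), and hence (1).

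Finally, let $\Delta$ be a triangulation and $\tau\in\Delta$. By Proposition~\ref{prop:half} and Lemma~\ref{lem:base}, the link of $\tau$ is homotopy equivalent to $S^{r-|\tau|-1}$ if $\tau\in\Delta^\circ$, and is contractible otherwise. Accordingly, $\sum_{\rho\in\lk\tau}(-1)^{|\rho|}$ is $(-1)^{r-|\tau|}$ or $0$. Comparing coefficients gives the polynomial identity
\begin{equation}\label{eq:poly}
\sum_{\sigma\in\Delta}\ \prod_{i\in\sigma}(t_i-1)=\sum_{\tau\in\Delta^\circ}(-1)^{r-|\tau|}\prod_{i\in\tau}t_i .
\end{equation}
Setting $t_i=h_i$ yields \eqref{eq:int}.
\end{proof}

The remaining lemma is an oriented matroid version of the valuation property of polarity \cite{Law}.

\begin{lem}\label{lem:nu}
Let $\cL'$ be the set of covectors of an extension $\cM\cup p$. There is an additive map $\nu\colon\ZZ^{\cL'}\to\ZZ$ with $\nu(h_S)=[p\in\conv(S)]$ for all $S\subseteq E$.
\end{lem}

\begin{proof}
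For $K\subseteq\cL'$, put $b(K)=0$ if some $Y\in K$ has $Y(p)=-$, and $b(K)=1$ otherwise. The indicator functions of the sets $\cL'_{\leq Z}$, for $Z\in\cL'$, form a basis of $\ZZ^{\cL'}$. Define $\nu$ by requiring $\nu(\one_K)=b(K)$ for these sets. By Proposition~\ref{prop:OM}(3), it is enough to prove the same equality for every set of the form
\[
K=\{Y\in\cL' : Y(j)\in A_j\text{ for all }j\in E\cup p\},\qquad 0\in A_j\subseteq\{+,0,-\}.
\]
We induct on the number of $j$ with $|A_j|=3$. If there are none, then $K=\cL'_{\leq Z}$, where $Z$ is the composition of all members of $K$.

Otherwise, choose such a $j$, and define $K_+$, $K_-$, $K_0$ by replacing $A_j$ with $\{0,+\}$, $\{0,-\}$, $\{0\}$. Then $\one_K=\one_{K_+}+\one_{K_-}-\one_{K_0}$. Suppose that $K_+$ and $K_-$ each contain a covector that is negative at $p$. Either one of these two covectors lies in $K_0$, or eliminating $j$ between them gives a member of $K_0$ that is negative at $p$. It follows that $b(K)=b(K_+)+b(K_-)-b(K_0)$ in all cases, which completes the induction.
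\end{proof}

\section{PL type of a triangulation}\label{sec:PL}

We need the following results from PL topology.

\begin{thm}\label{thm:PL}\leavevmode
\begin{enumerate}
\item For $d\neq 4$, a closed PL $d$-manifold homotopy equivalent to $S^d$ is a PL sphere. A compact contractible PL $3$-manifold is a PL ball.
\item The closure of the complement of a PL $d$-ball in a PL $d$-sphere is a PL ball.
\item If two PL $d$-balls intersect in a PL $(d-1)$-ball that lies in the boundary of each, then their union is a PL ball.
\item A collapsible PL manifold is a PL ball.
\end{enumerate}
\end{thm}

Part (1) is classical for $d\leq 2$. For $d=3$ it is Perelman's theorem \cite{MT} together with \cite{Moi}. For $d\geq 5$ it is due to Smale \cite{Sma}, with \cite{KM} used in dimension five. Parts (2)--(4) are in \cite[Chapter 3]{RS}.

\subsection{Spheres and balls}
We reduce balls to spheres by coning off the boundary, a familiar device in this subject (compare \cite{And,San}).

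\begin{proof}[End of the proof of Theorem~\ref{thm:main}]
We induct on $r$. The case $r=1$ is Proposition~\ref{prop:San}(2), so let $r\geq 2$.

Suppose that $\cM$ is totally cyclic. Its contractions are totally cyclic too, so the vertex links of $\Delta$ are PL spheres. Thus $\Delta$ is a closed PL manifold, and $\Delta\simeq S^{r-1}$ by Proposition~\ref{prop:half}. It is a PL sphere by Theorem~\ref{thm:PL}(1) if $r\neq 5$, and by Proposition~\ref{prop:five} below if $r=5$.

Suppose that $\cM$ is not totally cyclic. By induction and Proposition~\ref{prop:half}, $\Delta$ is a contractible PL manifold with boundary $\partial\Delta=\Delta\setminus\Delta^\circ$. Its dimension is positive, so the boundary is nonempty. Choose a basis $\{b_1,\dots,b_r\}$, and let $\cM\cup q$ be the lexicographic extension by $[b_1^-,\dots,b_r^-]$; see \cite[Section 7.2]{BLVSWZ}. Then $\{b_1,\dots,b_r,q\}$ is a spanning positive circuit, so $\cM\cup q$ is totally cyclic. We claim that
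\[
\widehat\Delta:=\Delta\cup(q*\partial\Delta)
\]
is a triangulation of $\cM\cup q$.

If $\tau\in\partial\Delta$, then some nonzero nonnegative covector of $\cM$ vanishes on $\tau$. Its lift to $\cM\cup q$ must be negative at $q$, so $\tau\cup q$ is independent. Thus $\widehat\Delta$ is generated by bases, and it suffices to verify \eqref{eq:all} for $\widehat\Delta$ at each covector $Y$ of $\cM\cup q$. If $Y(q)\neq-$, this is \eqref{eq:all} for $\Delta$. If $Y(q)=-$, then $X=Y|_E$ has $X^+\neq\emptyset$ by total cyclicity. The left side of \eqref{eq:all} is then $0$, and the right side is
\[
\sum_{\tau\in\Delta^\circ,\ \tau\subseteq X^-}(-1)^{|\tau|}=(-1)^r\sum_{\sigma\in\Delta[E\setminus X^-]}(-1)^{|\sigma|}=0.
\]
The first equality is \eqref{eq:poly} with $t_i=[i\in X^-]$, and the second follows from Proposition~\ref{prop:half}. This proves the claim.

By the totally cyclic case, $\widehat\Delta$ is a PL sphere. The complex $\Delta$ is the closure of the complement of the star of $q$, so it is a PL ball by Theorem~\ref{thm:PL}(2).
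\end{proof}

\subsection{Rank five}

\begin{prop}\label{prop:five}
Let $\Delta$ be a triangulation of a totally cyclic oriented matroid $\cM$ of rank five, and suppose that $\Delta$ is a closed PL $4$-manifold. Then $\Delta$ is a PL sphere.
\end{prop}

We may delete the loops. The idea is to map $\Delta$ to the plane using a quotient of rank two, and to show that the preimages of rays are $3$-balls.

Fix a tope $T$. A shortest path from $T$ to $-T$ in the tope graph crosses each atom exactly once \cite[Proposition 4.2.3]{BLVSWZ}, say in the order $a_1,\dots,a_n$. Choose $0<\theta_1<\dots<\theta_n<\pi$, write $u(\theta)=(\cos\theta,\sin\theta)$, and set
\[
v_i=T(i)\,u(\theta_j)\ \text{ for } i\in a_j,\qquad \ell_\theta(v)=\det(u(\theta),v),\qquad X_\theta(i)=\operatorname{sign}\ell_\theta(v_i).
\]
Up to sign, $X_\theta$ is a tope on the path or the common facet of two consecutive ones. So it is a nonzero covector, and both $X_\theta^+$ and $X_\theta^-$ are nonempty. Call $\theta$ \emph{regular} if it is not congruent to any $\theta_j$ modulo $\pi$.

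Two vertices of the same face of $\Delta$ lie in different atoms, so their vectors are linearly independent. Any two vertices of $\Delta$ have different vectors, because (I) forbids two parallel vertices of the same sign \cite[Lemma 2.7(1)]{EL}. Let $f\colon\Delta\to\RR^2$ be linear on faces, with $f(i)=v_i$. Define the \emph{wedges} and \emph{pages}
\[
W[\alpha,\beta]=f^{-1}\{t\,u(\theta): t\geq 0,\ \alpha\leq\theta\leq\beta\},\qquad W_\theta=W[\theta,\theta].
\]

\begin{lem}\label{lem:collapse}
Let $\alpha<\beta<\alpha+\pi$, and suppose that every angle strictly between $\alpha$ and $\beta$ is regular.
\begin{enumerate}
\item If $\beta$ is regular, then $W[\alpha,\beta]$ collapses to $W_\alpha$.
\item If $\alpha$ is regular, then $W[\alpha,\beta]$ deformation retracts onto $W_\alpha$.
\end{enumerate}
The same statements hold with the roles of the two endpoints exchanged.
\end{lem}

\begin{proof}
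Intersect each open face of $\Delta$ with the preimage of each relatively open face of the sector. This makes $W[\alpha,\beta]$ a polytopal complex. A face $\sigma$ contributes at most two open cells outside $W_\alpha$: a cell $A_\sigma$ over the open sector, and a cell $A'_\sigma$ over the open ray through $u(\beta)$. A vertex $i$ contributes a cell only if $v_i=u(\beta)$.

For $|\sigma|\geq 2$, the strictly positive combinations of the $v_i$ with $i\in\sigma$ form an open convex cone $K_\sigma\subseteq\RR^2$. Each boundary ray of $K_\sigma$ passes through one of these $v_i$. So $K_\sigma$ either contains the open sector or misses it. Call $\sigma$ \emph{crossing} if $|\sigma|\geq 2$ and $u(\beta)\in K_\sigma$. In that case both cells are nonempty, and $A'_\sigma$ is a facet of $A_\sigma$. Any other cell that has one of them as a face comes from a face strictly containing $\sigma$, and such a face is again crossing. We can therefore remove the pairs $(A'_\sigma,A_\sigma)$ for all crossing $\sigma$ by elementary collapses, in order of decreasing $|\sigma|$.

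Suppose that a nonempty cell $A_\sigma$ remains. Then $u(\beta)$ lies on the boundary of $K_\sigma$. Hence $u(\beta)=v_i$ for some $i\in\sigma$, and $\sigma\setminus i\subseteq X_\beta^-$. If no vertex $i$ of $\Delta$ has $v_i=u(\beta)$, we have thus collapsed to $W_\alpha$. This proves (1).

For (2), we may assume that such a vertex $i$ exists. It is unique. The complex $L=(\lk i)[X_\beta^-]$ is contractible, by Proposition~\ref{prop:half} applied to the covector $-X_\beta$ of $\cM/i$. Since $\alpha$ is regular, the vectors of the vertices of $L$ have angles in $(\beta-\pi,\alpha)$. So $\ell_\alpha f$ is negative on $L$ and positive at $i$. What remains after the collapses is the union of $W_\alpha$ and $(i*L)\cap\{\ell_\alpha f\geq 0\}$. The latter is a cone with apex $i$. It meets $W_\alpha$ exactly in its base, which is homeomorphic to $L$. A cone over a contractible polyhedron deformation retracts onto its base, and (2) follows.

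The last assertion follows by reflecting the plane.
\end{proof}

\begin{lem}\label{lem:pages}
Every page $W_\theta$ is a PL $3$-ball. If $\alpha<\beta\leq\alpha+\pi$ are regular, then $W[\alpha,\beta]$ is a PL $4$-manifold with boundary $W_\alpha\cup W_\beta$.
\end{lem}

\begin{proof}
We first show that the pages are contractible. If $\theta$ is regular, then $W[\theta,\theta+\pi]=\{\ell_\theta f\geq 0\}$ deformation retracts onto $\Delta[X_\theta^+]$, by shrinking the barycentric coordinates of the negative vertices. So it is contractible. Cut $[\theta,\theta+\pi]$ into short intervals, each with regular interior and at least one regular endpoint. Lemma~\ref{lem:collapse} then shows that $W[\theta,\theta+\pi]$ deformation retracts onto $W_\theta$. If $\theta$ is not regular, the same lemma gives $W_\theta\simeq W[\theta-\varepsilon,\theta]\simeq W_{\theta-\varepsilon}$ for small $\varepsilon>0$.

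For the local structure we use the following observation. Let $x$ lie in the relative interior of a face $\sigma$ of a closed triangulated PL manifold. Let $g$ be a map to $\RR^k$ that is linear on faces, vanishes at $x$, and has affine rank $k$ on $\sigma$. Then $g$ is a coordinate projection in a suitable PL chart at $x$. Indeed, a neighborhood of $x$ is a neighborhood of the origin in the product of the tangent space of $\sigma$ with the cone over $\lk\sigma$. There $g(y,z)=g'(y)+g''(z)$, with $g'$ linear and surjective and $g''$ piecewise linear. If $s$ is a linear section of $g'$, then the change of coordinates $(y,z)\mapsto(y+s(g''(z)),z)$ turns $g$ into $g'$.

Now let $x\in W_\theta$ lie in the relative interior of $\sigma$. There are three cases.
\begin{enumerate}
\item[(i)] Suppose $f(x)=0$. Then $|\sigma|\geq 2$. The affine span of $f(\sigma)$ contains $0$, so it is all of $\RR^2$. By the observation with $g=f$, a page is locally the product of a ray with $\RR^2$, and a wedge is locally the product of a sector with $\RR^2$.
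\item[(ii)] Suppose $f(x)\neq 0$ and $|\sigma|\geq 2$. Then $g=\ell_\theta f$ vanishes at $x$ but not on all of $\sigma$. So $W_\theta$ is locally a hyperplane, and a wedge with endpoint $\theta$ is locally a half-space.
\item[(iii)] Suppose $x$ is a vertex $i$. Then $\theta$ is not regular, so only the page needs to be considered. Put $g=\ell_\theta f$. Near $i$, the page is the cone over $\Sigma=\lk i\cap\{g=0\}$. As $g$ vanishes at no vertex of $\lk i$, the observation shows that $\lk i\cap\{g\geq 0\}$ is a compact $3$-manifold with boundary $\Sigma$. This manifold deformation retracts onto $(\lk i)[X_\theta^+]$, which is contractible by Proposition~\ref{prop:half}. By Lefschetz duality, the closed surface $\Sigma$ is a homology sphere, and hence a $2$-sphere.
\end{enumerate}
This proves the assertion about wedges, and shows that every page is a compact PL $3$-manifold. Being contractible, it is a ball by Theorem~\ref{thm:PL}(1).
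\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:five}]
Choose $0=\alpha_0<\theta_1<\alpha_1<\dots<\theta_n<\alpha_n=\pi$. Apply Lemma~\ref{lem:collapse}(1) on both sides of $\theta_j$. It shows that the PL manifold $W[\alpha_{j-1},\alpha_j]$ collapses to the ball $W_{\theta_j}$. So this manifold is a PL $4$-ball by Theorem~\ref{thm:PL}(4). For $j\geq 2$, it meets $W[0,\alpha_{j-1}]$ in the $3$-ball $W_{\alpha_{j-1}}$, which lies in the boundary of both. By Theorem~\ref{thm:PL}(3) and induction on $j$, the wedge $W[0,\pi]$ is a PL $4$-ball. In the same way, so is $W[\pi,2\pi]$. Thus $\Delta$ is the union of two PL balls along their common boundary $W_0\cup W_\pi$. A PL homeomorphism between the boundaries of two balls extends over the balls by coning, so $\Delta$ is a PL sphere.
\end{proof}

\subsection{Circuits}
In the realizable case, the two halves of a circuit have intersecting convex hulls, so they cannot both be faces of a triangulation. For a general oriented matroid, there may be no extension that witnesses the intersection, and (I) does not apply directly. Triangulations that never contain both halves of a circuit are studied in \cite{Ram} under the name \emph{circuit admissible}. We show that the condition is automatic.

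\begin{cor}\label{cor:circuit}
If $\Delta$ is a triangulation of $\cM$, then no signed circuit $C$ has both $C^+\in\Delta$ and $C^-\in\Delta$.
\end{cor}

\begin{proof}
We induct on $r$, the case $r=1$ being Proposition~\ref{prop:San}(2). Let $r\geq 2$. After replacing $\Delta$ by $\widehat\Delta$ if necessary, we may assume that $\cM$ is totally cyclic, so that $\Delta$ is a sphere. Suppose that $C$ is such a circuit. Both of its halves are nonempty, since faces are independent. Put
\[
\tau=C^-,\qquad U=\{X\in\cL:\tau\subseteq X^-\}\subseteq\cL^+,\qquad \Delta'=\bigcup_{X\in U}\Delta[X^+].
\]
Consider the pairs $(\sigma,X)$ in \eqref{eq:Pi} with $\Gamma=\Delta$ and $X\in U$. As in Lemma~\ref{lem:fib}, the projections of this poset to $\Delta'$ and to $U$ have fibers homotopy equivalent to $\{X\in U:\sigma\subseteq X^+\}$ and $\Delta[X^+]$, respectively. All of these are contractible, and so is $U$. By Theorem A, $\Delta'$ is contractible. By Alexander duality, its complement in the sphere $\Delta$ is connected.

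By Proposition~\ref{prop:OM}(2), a face $\sigma$ lies outside $\Delta'$ if and only if
\begin{enumerate}
\item[(a)] $\sigma\cap\tau\neq\emptyset$, or
\item[(b)] some signed circuit $D$ has $D^+\subseteq\sigma$ and $D^-\subseteq\tau$.
\end{enumerate}
Each condition is preserved when $\sigma$ is enlarged, so each defines an open subset of the complement. These subsets are nonempty, since $\tau$ satisfies (a) and $C^+$ satisfies (b). Hence some face $\sigma$ satisfies both conditions. Take $i\in\sigma\cap\tau$. The restriction of $D$ to $E\setminus i$ is a nonzero vector of $\cM/i$, so some signed circuit $D'$ of $\cM/i$ lies below it. The halves of $D'$ are contained in $\sigma\setminus i$ and $\tau\setminus i$, so they are faces of $\lk i$. This contradicts the induction hypothesis.
\end{proof}

\section{Examples}\label{sec:ex}

Let $\cM$ be the acyclic oriented matroid of rank three given by the following points of the affine plane:
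\[
1=(-1,0),\quad 2=(1,0),\quad 3=(0,0),\quad 4=(0,1),\quad 5=(0,-1).
\]

\subsection{A quotient}
The bases $124$ and $125$ generate a triangulation $\Delta$ with $\Delta^\circ=\{124,125,12\}$. Formula \eqref{eq:int} reads
\[
h_E=h_{124}+h_{125}-h_{12}.
\]
The map $\Omega_\chi$ kills the last term, and gives $\Omega(\cM,\chi)=\chi(124)e_{124}+\chi(125)e_{125}$.

The projection $(x,y)\mapsto x+2y$ defines a quotient $\cN$ of rank two, whose points occur in the order $5,1,3,2,4$. Let $\psi$ be positive on pairs that increase in this order. Now all three terms contribute, and Corollary~\ref{cor:quotient} becomes the Orlik--Solomon identity
\[
e_{54}=e_{14}+e_{52}-e_{12}.
\]

\subsection{A dissection}
The bases $124$, $135$ and $235$ generate a complex $\Gamma$ that is not a triangulation. We have $e_{12}=e_{13}+e_{32}$ in $\OS^\bullet(\rM)$, and $\chi(125)=\chi(135)=\chi(325)$. So $\sum_{B\in\Gamma}\chi(B)e_B$ still equals $\Omega(\cM,\chi)$, and the formula of \cite{EL} does not distinguish $\Gamma$ from a triangulation.

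The lifted identity does. Let $X$ be the tope with $X^-=\{1,2,3,4\}$. Then $\Gamma[X^-]$ consists of the triangle $124$ and the edges $13$ and $23$, so it is homotopy equivalent to a circle. At $X$, the right side of \eqref{eq:all} is $1$, while the left side is $0$.

\end{document}
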